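\documentclass{amsart}

\usepackage{amssymb,enumerate,url}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[Elliptic curves over cyclotomic fields]{Elliptic curves with no new points over infinitely many cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve with $L(E,1) \ne 0$. We show that
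$E(\Q(\zeta_p)^+)=E(\Q)$ for infinitely many primes $p$.
There are no exceptions among curves with complex multiplication, and at most
two exceptional curves for any other $j$-invariant. Using the recent
$2$-converse theorem, we also show that 100\% of elliptic curves over $\Q$
have infinitely many quadratic twists $E'$ such that
$E'(\Q(\mu_{p^\infty}))=0$ for infinitely many primes $p$.
\end{abstract}

\keywords{Elliptic curves, cyclotomic fields, Diophantine stability, twisted $L$-values}
\subjclass[2020]{Primary 11G05, Secondary 11G40, 11N36}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$, and denote by $E^{(d)}$ its quadratic
twist by $d$. For a prime $p$, let $\Q(\mu_{p^\infty})$ be the union of the
cyclotomic fields $\Q(\zeta_{p^n})$. The maximal real subfield of an abelian
field $F$ is denoted by $F^+$. Siksek \cite{Siksek} showed that if $E(\Q)=0$,
and $p$ is a prime of good reduction with
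\begin{equation}\label{eqn:Siksek}
\gcd(p(p-1),\#E(\F_p))=1,
\end{equation}
then the punctured curve $E-0$ has no integral points over $\Z[\zeta_{p^n}]$
for any $n$. His argument, which works for all abelian varieties, forces every
point to reduce to the origin at the prime above $p$. It leaves open whether
non-integral points exist, and whether there are infinitely many such primes.
In this paper we ask for infinitely many primes $p$ such that $E$ acquires no
new points at all. This is a question of Diophantine stability in the sense of
Mazur and Rubin \cite{MRstability}, for a prescribed family of fields of
unbounded degree.

For a fixed prime $p$ of good reduction, $E(\Q(\mu_{p^\infty}))$ is finitely
generated, by theorems of Kato \cite{Kato}, Rohrlich \cite{Rohrlich} and Ribet
\cite{Ribet}. Much less is known as $p$ varies. Chinta \cite{Chinta} proved
that $L(E,\chi,1) \ne 0$ if $p$ is large and $\chi$ is a character modulo $p$
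of order greater than $p^{7/8+\varepsilon}$. He deduced that the analytic rank
of $E$ over $\Q(\zeta_p)$ is $O(p^{7/8+\varepsilon})$. The exponent $7/8$ was
lowered to $45/52$ by Dasgupta and Khan \cite{DK}, and recently to $7/10$
\cite{PowerSaving}. Mazur and Rubin \cite{MRconj} expect vanishing twists of
large order to be very rare. However, as far as we know, no elliptic curve has
been shown to have bounded rank over $\Q(\zeta_p)$, or over $\Q(\zeta_p)^+$,
along any infinite sequence of primes $p$.

\begin{thm}\label{thm:real}
Let $E$ be an elliptic curve over $\Q$.
\begin{enumerate}[(a)]
\item Suppose $E$ does not have complex multiplication. With at most two
exceptions, every quadratic twist $E'$ of $E$ with $L(E',1) \ne 0$ satisfies
\[
E'(\Q(\mu_{p^\infty})^+) \; = \; E'(\Q)
\]
for infinitely many primes $p$. If there are two exceptions, then each is the
twist of the other by $3$.
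\item Suppose $E$ has complex multiplication by an order in $K$, and
$L(E,1) \ne 0$. Then $E(\Q(\zeta_p)^+)=E(\Q)$ for infinitely many primes $p$.
If $K$ is neither $\Q(\sqrt{-1})$ nor $\Q(\sqrt{-3})$, then the same holds
with $\Q(\mu_{p^\infty})^+$ in place of $\Q(\zeta_p)^+$.
\end{enumerate}
\end{thm}

\begin{example}
The curve \texttt{67a1}, given by
\[
E \; : \; Y^2+Y=X^3+X^2-12X-21,
\]
is the running example of \cite{Siksek}. It has discriminant $-67$, it is alone
in its isogeny class, and $L(E,1)$ equals its real period \cite{Cremona}.
Its $2$-division polynomial has no root modulo $17$, so
$L(E^{(17)},1) \ne 0$ by \cite[Theorem 1.1]{Zhai}. By
Theorem~\ref{thm:real}, at least one of $E$ and $E^{(17)}$ has no non-zero
point over $\Q(\mu_{p^\infty})^+$ for infinitely many $p$.
\end{example}

For the full cyclotomic field we must also deal with odd characters.
We begin with a specific curve.

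\begin{thm}\label{thm:congruent}
Let $E$ be the curve $Y^2=X^3-X$. For large $x$, the number of primes $p \le x$
such that $E(\Q(\zeta_p))=E[2]$ is $\gg x/(\log x)^2$.
\end{thm}

\begin{cor}
There are infinitely many primes $p$ such that every solution of
$a^4+b^4=c^4$ in $\Q(\zeta_p)$ has $abc=0$.
\end{cor}
\begin{proof}
If $abc \ne 0$, then $(c^2/b^2,\, a^2c/b^3)$ is a point on $Y^2=X^3-X$ with
$Y \ne 0$.
\end{proof}

Our last theorem treats the whole cyclotomic tower for a general
$j$-invariant.

\begin{thm}\label{thm:full}
Let $E$ be an elliptic curve over $\Q$. Suppose that
\begin{enumerate}[(i)]
\item $E$ has no rational point of order $2$;
\item at least two primes $\ge 5$ divide the denominator of $j(E)$ to an odd
power.
\end{enumerate}
Then there are infinitely many squarefree $d>0$ such that
\[
E^{(d)}(\Q(\mu_{p^\infty})) \; = \; 0
\]
for infinitely many primes $p$. For large $X$, the number of such $d \le X$ is
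$\gg X/(\log X)^{2/3}$.
\end{thm}

Conditions (i) and (ii) hold for 100\% of elliptic curves ordered by height.
For (ii), observe that a prime $\ell \ge 5$ divides the discriminant exactly
once with probability $1/\ell+O(1/\ell^2)$, independently for any finite set of
primes.

\bigskip

\noindent \textbf{Remark.}
In each theorem we prove that $L(E,\chi,1) \ne 0$, for the curve in question,
for \emph{every} character $\chi$ of the field in question. The method has
limits. It does not apply to curves of positive rank, and the primes it
produces have density zero. We do not believe that the exceptions in
Theorem~\ref{thm:real}(a) exist, but we cannot rule them out. The proof of
Theorem~\ref{thm:full} quotes the $2$-converse theorem from the preprint
\cite{Converse}. The other proofs rely only on published results.

\bigskip

We use primes of the form $p=2rq+1$, where $q$ is prime and $r$ is either $1$
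or a prime larger than $p^{1/4+\delta}$. These were constructed by Heath-Brown
\cite{HB} in his work on Artin's primitive root conjecture. Characters of order
$rq$ and $2rq$ are covered by Chinta's theorem. For characters of order $r$ or
$q$ we use a congruence with $L(E,1)$, as do Fearnley, Kisilevsky and Kuwata
\cite{FKK} for a fixed prime order. This leads back to the odd part of
condition \eqref{eqn:Siksek}. We cannot verify that condition for a given
curve, but it cannot fail for two curves with opposite traces of Frobenius.
This way of allowing a few exceptions is modelled on \cite{GM} and \cite{HB}.
For characters of order $2r$ or $2q$ the congruence is with the algebraic part
of $L(E^{(-p)},1)$. That integer is usually of size about $p^{1/2}$, and it is
essentially a square. So it has no prime factor larger than $p^{1/4+\delta}$,
and Heath-Brown's exponent is just large enough.

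Section~\ref{sec:Lvalues} contains the congruences, and
Section~\ref{sec:primes} introduces the primes. Theorem~\ref{thm:real} is
proved in Section~\ref{sec:proofreal}. Section~\ref{sec:odd} deals with odd
characters and proves Theorem~\ref{thm:congruent}. In
Section~\ref{sec:Frobenius} we obtain some control over the Frobenius elements
of our primes in non-abelian extensions. We combine this with a $2$-descent in
Section~\ref{sec:prooffull} to prove Theorem~\ref{thm:full}.

\section{Congruences between twisted $L$-values}\label{sec:Lvalues}

In this section $E/\Q$ is an elliptic curve of conductor $N$, and
$f=\sum a_n e^{2\pi i n z}$ is the associated newform. The prime $p$ is always
odd and does not divide $N$. For a Dirichlet character $\chi$ we write
$L(E,\chi,s)$ for the twist of $L(E,s)$ by the primitive character inducing
$\chi$. The meaning of \lq sufficiently large\rq\ may depend on $E$.

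\begin{lem}\label{lem:points}
Let $p$ be sufficiently large, and let $F \subseteq \Q(\mu_{p^\infty})$ be a
subfield. Suppose $L(E,\chi,1) \ne 0$ for every finite order character $\chi$
of $\Gal(F/\Q)$. Then $E(F)=E(\Q)$, and this group is finite.
\end{lem}
\begin{proof}
Let $F_0 \subseteq F$ be a number field. By Kato's theorem
\cite[Corollary 14.3]{Kato}, the $\chi$-part of $E(F_0)$ is finite whenever
$L(E,\chi,1) \ne 0$. Hence $E(F)$ is a torsion group. By Ribet's theorem
\cite{Ribet}, $E$ has only finitely many torsion points over the maximal
abelian extension of $\Q$. They generate a number field $F_1$. If $p$ is
unramified in $F_1$ then $F \cap F_1=\Q$, and so $E(F)=E(\Q)$.
\end{proof}

We shall need Chinta's theorem only for characters of order at least
$(p-1)/2$. See \cite{Chinta}, or \cite[Theorem 1.2]{DK} for a stronger
statement.

\begin{thm}[Chinta]\label{thm:Chinta}
Let $\varepsilon>0$, and let $p$ be sufficiently large in terms of $E$ and
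$\varepsilon$. Then $L(E,\chi,1) \ne 0$ for every character $\chi$ modulo $p$
of order greater than $p^{7/8+\varepsilon}$.
\end{thm}

We recall some standard facts about modular symbols \cite[Chapter I]{MTT}.
For $t \in \Q/\Z$ put $\lambda(t)=2\pi \int_0^\infty f(t+iy)\, dy$.
There are non-zero complex numbers $\Omega^+$, $\Omega^-$, which we fix, such
that
\[
[t]^{\pm} \; := \; \frac{\lambda(t) \pm \lambda(-t)}{2\Omega^{\pm}} \; \in \; \Z
\]
for all $t$. We have $[0]^+=L(E,1)/\Omega^+$, and the Hecke relation
\begin{equation}\label{eqn:Hecke}
a_p \, [t]^{\pm} \; = \; [pt]^{\pm}+\sum_{b=0}^{p-1} \left[\frac{t+b}{p}\right]^{\pm}.
\end{equation}
For a character $\chi$ modulo $p^n$ with $n \ge 1$, not necessarily primitive,
let
\[
\Theta_n(\chi) \; = \; \sum_{a \in (\Z/p^n\Z)^\times} \chi(a) \, [a/p^n]^{\pm},
\]
where the sign is that of $\chi(-1)$. If $\chi$ is primitive then
\begin{equation}\label{eqn:Birch}
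\Theta_n(\chi) \; = \; \tau(\chi) \, L(E,\overline{\chi},1)/\Omega^{\pm},
\end{equation}
where the Gauss sum $\tau(\chi)$ has absolute value $p^{n/2}$.
As $L(E,\overline{\chi},1)$ is the complex conjugate of $L(E,\chi,1)$,
we see that, for primitive $\chi$, the value $L(E,\chi,1)$ vanishes if and only
if $\Theta_n(\chi)$ does. For the principal character $\mathbf{1}$, taking
$t=0$ in \eqref{eqn:Hecke} gives
\begin{equation}\label{eqn:principal}
\Theta_1(\mathbf{1}) \; = \; (a_p-2) \, [0]^+.
\end{equation}

\begin{lem}\label{lem:congruence}
Let $\ell$ be an odd prime. Let $\chi$ and $\psi$ be characters modulo $p^n$,
where $\chi$ has order $k$ coprime to $\ell$, and $\psi$ has order $\ell^e>1$.
If $\Theta_n(\chi\psi)=0$ then $\Theta_n(\chi) \in \ell \, \Z[\zeta_k]$.
\end{lem}
\begin{proof}
The $\ell^e$-th cyclotomic polynomial is irreducible over $\Q(\zeta_k)$, and
takes the value $\ell$ at $1$. Hence there is a homomorphism of
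$\Z[\zeta_k]$-algebras
\[
\Z[\zeta_k,\zeta_{\ell^e}] \; \longrightarrow \; \Z[\zeta_k]/\ell\,\Z[\zeta_k],
\qquad \zeta_{\ell^e} \mapsto 1.
\]
As $\psi$ is even, it sends $\Theta_n(\chi\psi)$ to the class of
$\Theta_n(\chi)$.
\end{proof}

The next lemma lets us pass from conductor $p$ to the whole tower.

\begin{lem}\label{lem:tower}
Let $p$ be sufficiently large, with $a_p \ne 0$, $1$. Let $\chi$ be a character
modulo $p$ such that $L(E,\chi,1) \ne 0$. Then $L(E,\chi\psi,1) \ne 0$ for
every character $\psi$ whose order and conductor are powers of $p$.
\end{lem}
\begin{proof}
Suppose $L(E,\chi\psi,1)=0$. Then $\psi$ has conductor $p^n$ with $n \ge 2$,
and $\chi\psi$ is primitive modulo $p^n$. Let $k$ be the order of $\chi$. By
Lemma~\ref{lem:congruence}, $p$ divides $\Theta_n(\chi)$ in $\Z[\zeta_k]$.

Take $t=a/p^i$ in \eqref{eqn:Hecke}, multiply by $\chi(a)$, and sum over
$a \in (\Z/p^i\Z)^\times$. We obtain
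\begin{align*}
\Theta_2(\chi) &= a_p \Theta_1(\chi)-[0]^{\pm} \sum_{a=1}^{p-1} \chi(a),\\
\Theta_{i+1}(\chi) &= a_p \Theta_i(\chi)-p\, \Theta_{i-1}(\chi) \qquad (i \ge 2).
\end{align*}
By Hasse's bound, $p \nmid a_p(a_p-1)$.

Suppose first that $\chi=\mathbf{1}$. Then \eqref{eqn:principal} gives
$\Theta_n(\mathbf{1}) \equiv a_p^{n-2}(a_p-1)^2\,[0]^+ \pmod{p}$. So $p$ divides
the non-zero integer $[0]^+$, which is false for large $p$.

Suppose next that $\chi \ne \mathbf{1}$. Then
$\Theta_n(\chi) \equiv a_p^{n-1}\Theta_1(\chi) \pmod{p}$, so $\Theta_1(\chi)/p$
is a non-zero algebraic integer. One of its conjugates has absolute value at
least $1$. By \eqref{eqn:Birch} there is therefore a primitive character
$\chi'$ modulo $p$ with
$\lvert L(E,\chi',1) \rvert \ge \lvert \Omega^{\pm} \rvert \, p^{1/2}$.
For large $p$ this contradicts the subconvexity bound
$L(E,\chi',1) \ll_{E,\varepsilon} p^{3/8+\varepsilon}$ of Blomer and Harcos
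\cite{BH}.
\end{proof}

\section{Primes $p$ such that $p-1$ has few prime factors}\label{sec:primes}

We call a residue class $u \bmod v$ \textbf{admissible} if
\[
16 \mid v, \qquad u \equiv 3 \pmod{4}, \qquad \gcd(u(u-1)/2,\, v)=1.
\]
The following is the case $K=2$ of \cite[Lemma 1]{HB}.

\begin{thm}[Heath-Brown]\label{thm:HB}
Let $u \bmod v$ be admissible. There are $\delta>0$ and $c>0$ with the
following property. Let $\cH$ be the set of primes $p \equiv u \pmod{v}$ such
that
\begin{equation}\label{eqn:shape}
p-1 \; = \; 2rq,
\end{equation}
where $q$ is a prime with $q>p^{1/2+\delta}$, and either $r=1$ or $r$ is a
prime with $r>p^{1/4+\delta}$. Then, for all large $x$,
\[
\#\{p \in \cH \; : \; p \le x\} \; \ge \; c \cdot \frac{x}{(\log x)^2}.
\]
\end{thm}

We refer to $\cH$ as a \textbf{Heath-Brown set} for the class $u \bmod v$.
For $p \in \cH$, the letters $r$ and $q$ are always as in \eqref{eqn:shape},
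and \lq sufficiently large\rq\ may now depend on $\cH$ too. A set of primes is
\textbf{negligible} if it has $o(x/(\log x)^2)$ elements up to $x$. Thus $\cH$
is not negligible. If $E$ does not have complex multiplication, then the primes
with $a_p=0$ form a negligible set, since there are $O(x^{3/4})$ of them up to
$x$ by \cite{Elkies}.

\begin{lem}\label{lem:signs}
Let $T$ be a finite set of primes containing $2$ and $3$, and let
$v=8\prod_{\ell \in T} \ell$. For each $\ell \in T$ other than $3$, choose
$\epsilon_\ell=\pm 1$. There is an admissible class $u \bmod v$ whose primes
$p$ satisfy
\[
\left(\frac{-1}{p}\right)=-1, \qquad \left(\frac{3}{p}\right)=1, \qquad
\left(\frac{\ell}{p}\right)=\epsilon_\ell \quad (\ell \in T,\ \ell \ne 3).
\]
\end{lem}
\begin{proof}
Take $u \equiv 2 \pmod{3}$. Take $u \equiv 7$ or $3 \pmod{16}$ according as
$\epsilon_2=1$ or $-1$. For $\ell \ge 5$, quadratic reciprocity gives
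$(\frac{\ell}{p})=(\frac{-u}{\ell})$. We obtain either sign by taking $u$ to be
$4$ or a non-residue modulo $\ell$. In both cases
$u \not\equiv 0$, $1 \pmod{\ell}$.
\end{proof}

We say that an odd prime $p$ of good reduction is \textbf{obstructed} for $E$
if
\[
\gcd\left(p(p-1)/2,\; \#E(\F_p)\right) \; > \; 1.
\]

\begin{lem}\label{lem:obstructed}
Let $\cH$ be a Heath-Brown set, and let $E/\Q$ be an elliptic curve.
\begin{enumerate}[(a)]
\item Let $d \ne 0$. Only finitely many $p \in \cH$ with $(\frac{d}{p})=-1$ are
obstructed for both $E$ and $E^{(d)}$.
\item If $E$ has complex multiplication, then the primes $p \in \cH$ that are
obstructed for $E$ form a negligible set.
\end{enumerate}
\end{lem}
\begin{proof}
Let $p \in \cH$ be large and obstructed for $E$. We have
$\#E(\F_p)=p+1-a_p$ and $\lvert a_p \rvert+2 \le 2\sqrt{p}+2<q$. By considering
the primes $p$, $q$ and $r$ in turn, we find that
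\begin{equation}\label{eqn:cases}
a_p \in \{1,2\}, \qquad \text{or} \qquad r>1 \text{ and } a_p \equiv 2 \pmod{r}.
\end{equation}
Let $\ell$ be the smallest prime factor of $rq$. In all cases $a_p \equiv 1$ or
$2 \pmod{\ell}$.

If $(\frac{d}{p})=-1$ and $p$ is also obstructed for $E^{(d)}$, then similarly
$-a_p \equiv 1$ or $2 \pmod{\ell}$. Hence $\ell \le 4$. As $\ell>p^{1/4}$, this
proves (a).

For (b), let $-D$ be the discriminant of the field of complex multiplication.
Since $a_p \ne 0$, the Frobenius endomorphism at $p$ is an integer of this
field. Thus $4p=a_p^2+Db^2$ for some integer $b \ne 0$. There are $O(x^{1/2})$
such primes $p \le x$ with $a_p \in \{1,2\}$. In the second case of
\eqref{eqn:cases}, the prime $r$ divides $4p-a_p^2=Db^2$, and so it divides
$b$. If $x/2<p \le x$ then $(x/2)^{1/4}<r \le 2\sqrt{x}$. For each $r$ in this
range there are $O(x/r^2)$ possible pairs $(a_p,b)$, and the pair determines
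$p$. Summing over $r$ gives $O(x^{3/4})$ primes, which proves (b).
\end{proof}

\section{Proof of Theorem~\ref{thm:real}}\label{sec:proofreal}

\begin{prop}\label{prop:even}
Let $\cH$ be a Heath-Brown set, and suppose $L(E,1) \ne 0$. Let $p \in \cH$ be
sufficiently large, and not obstructed for $E$. Then $L(E,\chi,1) \ne 0$ for
every even character $\chi$ modulo $p$. If $a_p \ne 0$, the same holds for
every even character of $p$-power conductor.
\end{prop}
\begin{proof}
The even characters modulo $p$ are those of order dividing $rq$. The principal
character is covered by our hypothesis, and those of order $rq$ by
Theorem~\ref{thm:Chinta}. Any other has prime order $\ell \in \{r,q\}$. Suppose
$L(E,\chi,1)=0$ for such a $\chi$. By Lemma~\ref{lem:congruence} and
\eqref{eqn:principal}, the prime $\ell$ divides $(a_p-2)[0]^+$. Now $[0]^+$ is
a fixed non-zero integer and $\ell>p^{1/4}$, so $\ell \mid a_p-2$. Therefore
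$\ell$ divides $\#E(\F_p)=(p-1)-(a_p-2)$, and $p$ is obstructed. This
contradiction proves the first claim.

Every even character of $p$-power conductor has the form $\chi\psi$, where
$\chi$ is an even character modulo $p$ and $\psi$ has $p$-power order. As $p$
is not obstructed, $a_p \ne 1$. So the second claim follows from
Lemma~\ref{lem:tower}.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:real}}
For (a), let $E_1$ and $E_2=E_1^{(d)}$ be twists of $E$ with non-zero central
values, where $d$ is squarefree and $d \ne 1$, $3$. By Lemma~\ref{lem:signs}
there is an admissible class whose primes satisfy $(\frac{d}{p})=-1$. Let $\cH$
be a Heath-Brown set for it. By Lemma~\ref{lem:obstructed}(a), there is some
$i \in \{1,2\}$ such that the primes of $\cH$ that are not obstructed for $E_i$
form a non-negligible set. This remains true after we discard the primes with
$a_p(E_i)=0$. Proposition~\ref{prop:even} and Lemma~\ref{lem:points} give
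$E_i(\Q(\mu_{p^\infty})^+)=E_i(\Q)$ for all large $p$ in the remaining set. So
$E_1$ and $E_2$ are not both exceptions. Hence any two distinct exceptions are
twists of each other by $3$, and there cannot be three.

For (b), let $\cH$ be any Heath-Brown set. The first claim follows from
Lemma~\ref{lem:obstructed}(b), Proposition~\ref{prop:even} and
Lemma~\ref{lem:points}. If $K \ne \Q(\sqrt{-1})$, $\Q(\sqrt{-3})$, then
Lemma~\ref{lem:signs} lets us choose $\cH$ to consist of primes that split in
$K$. These have $a_p \ne 0$ whenever the reduction is good, and the second
claim follows in the same way. \qed

\section{Odd characters}\label{sec:odd}

For a prime $p \equiv 3 \pmod{4}$ not dividing $N$, let $\eta_p$ be the
Legendre symbol modulo $p$. This is an odd character,
$L(E,\eta_p,s)=L(E^{(-p)},s)$, and $\Theta_1(\eta_p)$ is a rational integer.

\begin{lem}\label{lem:square}
Suppose $L(E,1) \ne 0$. There is a constant $\ell_0$, depending only on $E$,
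with the following property. If $p \equiv 3 \pmod{4}$ is a prime with
$p \nmid 3N$ and $L(E,\eta_p,1) \ne 0$, then $\ord_\ell \Theta_1(\eta_p)$ is
even for every prime $\ell>\ell_0$.
\end{lem}
\begin{proof}
Let $K=\Q(\sqrt{-p})$. The $L$-function $L(E,s)L(E,\eta_p,s)$ of $E/K$ does not
vanish at $s=1$, so its sign is $+1$. We apply Waldspurger's formula, in the
explicit form of Cai, Shu and Tian \cite[Theorem 1.2]{CST}, to the trivial
character of $\Pic(\mathcal{O}_K)$. It provides a definite quaternion algebra
$B \supset K$, and an order $R \supset \mathcal{O}_K$ of $B$ with reduced
discriminant $N$, such that the following holds. Consider the functions on the
finite set $B^\times \backslash \widehat{B}^\times/\widehat{R}^\times$ on which
the Hecke operator $T_\ell$ acts by $a_\ell$ for every $\ell \nmid N$. They
form a line, and if $\phi$ spans this line then
\begin{equation}\label{eqn:Waldspurger}
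L(E,1) \, L(E,\eta_p,1) \; = \;
\frac{8\pi^2 (f,f)}{\sqrt{p} \; \langle \phi,\phi \rangle}
\; \Bigl\lvert \sum_{t \in \Pic(\mathcal{O}_K)} \phi(t) \Bigr\rvert^2 .
\end{equation}
Here $(f,f)$ is the Petersson norm, and $\langle\, ,\, \rangle$ is an inner
product depending only on $R$.

Up to isomorphism there are only finitely many quaternion orders of reduced
discriminant $N$. For each one that occurs we fix $\phi$ once and for all. The
Hecke operators have integer matrices and the $a_\ell$ are integers, so we may
take $\phi$ to be integer-valued. Since $\tau(\eta_p)=i\sqrt{p}$, formulae
\eqref{eqn:Birch} and \eqref{eqn:Waldspurger} show that
$\Theta_1(\eta_p)=\kappa m^2$, where $m$ is a non-zero integer and $\kappa$
lies in a finite set depending only on $E$. Each $\kappa$ that occurs is a
non-zero rational number. Take $\ell_0$ to exceed the absolute values of their
numerators and denominators.
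\end{proof}

\begin{prop}\label{prop:odd}
Let $\cH$ be a Heath-Brown set, and suppose $L(E,1) \ne 0$. The following holds
for all $p \in \cH$ outside a negligible set. If $L(E^{(-p)},1) \ne 0$, then
$L(E,\chi,1) \ne 0$ for every odd character $\chi$ modulo $p$. If moreover
$a_p \ne 0$, $1$, the same holds for every odd character of $p$-power
conductor.
\end{prop}
\begin{proof}
Let $p \in \cH$ be large with $L(E,\eta_p,1) \ne 0$, and suppose that
$L(E,\chi,1)=0$ for some odd $\chi$ modulo $p$. Write $\chi=\eta_p\psi$, where
the order of $\psi$ divides $rq$. This order is not $1$, and by
Theorem~\ref{thm:Chinta} it is not $rq$. So it is a prime
$\ell>p^{1/4+\delta}$. By Lemma~\ref{lem:congruence}, the non-zero integer
$\Theta_1(\eta_p)$ is divisible by $\ell$. By Lemma~\ref{lem:square} it is
divisible by $\ell^2$. Now \eqref{eqn:Birch} gives
\begin{equation}\label{eqn:large}
\lvert L(E,\eta_p,1) \rvert \; \ge \; \lvert \Omega^- \rvert \, \ell^2 p^{-1/2}
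\; > \; \lvert \Omega^- \rvert \, p^{2\delta}.
\end{equation}
On the other hand, the quadratic large sieve \cite{HBsieve} yields the second
moment bound
\[
\sum_{\substack{p \le x,\ p \nmid N \\ p \equiv 3 \ (\mathrm{mod}\ 4)}}
\lvert L(E,\eta_p,1) \rvert^2 \; \ll_{E,\varepsilon} \; x^{1+\varepsilon};
\]
see \cite{PP}, where the sum runs over all fundamental discriminants coprime to
$N$. Hence $O(x^{1-3\delta})$ primes $p \in (x/2,x]$ satisfy \eqref{eqn:large},
and such primes form a negligible set. This proves the first claim. The second
follows from Lemma~\ref{lem:tower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:congruent}]
The curve $E : Y^2=X^3-X$ has complex multiplication, $L(E,1) \ne 0$ and
$E(\Q)=E[2]$. Moreover $E^{(-p)} \cong E^{(p)}$, and it is classical that
$L(E^{(p)},1) \ne 0$ for every prime $p \equiv 3 \pmod{8}$; see \cite{Tunnell}.
Let $\cH$ be a Heath-Brown set for the class $3 \bmod 16$. By
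Lemma~\ref{lem:obstructed}(b) and Propositions~\ref{prop:even}
and~\ref{prop:odd}, all $p \in \cH$ outside a negligible set satisfy
$L(E,\chi,1) \ne 0$ for every $\chi$ modulo $p$. Now apply
Lemma~\ref{lem:points} and Theorem~\ref{thm:HB}.
\end{proof}

\section{Frobenius elements of Heath-Brown primes}\label{sec:Frobenius}

Write $G_\Q=\Gal(\overline{\Q}/\Q)$, and let $\sigma_p$ denote a Frobenius
element at $p$. For a curve without rational $2$-torsion, the condition on $p$
that we use to ensure $L(E^{(-p)},1) \ne 0$ is not a congruence, so
Theorem~\ref{thm:HB} does not allow us to impose it. In this section we show
that a Heath-Brown set cannot avoid infinitely many independent conditions of
this kind.

We call a locally constant class function on $G_\Q$ \textbf{balanced} if it is
orthogonal, for Haar measure, to every continuous homomorphism
$G_\Q \rightarrow \C^\times$. Such a function has mean zero on every fibre of
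$G_\Q \rightarrow \Gal(\Q(\zeta_W)/\Q)$, for every $W$.

\begin{prop}\label{prop:independent}
Let $\cH$ be a Heath-Brown set. Let $X_1,X_2,\dotsc$ be class functions
$G_\Q \rightarrow \{0,\pm 1\}$. Suppose that
\begin{enumerate}[(i)]
\item $X_i$ factors through $\Gal(F_i/\Q)$, where $F_i/\Q$ is Galois of degree
at most $24$;
\item $X_iX_j$ is balanced whenever $i \ne j$.
\end{enumerate}
Then the set $\{p \in \cH : X_i(\sigma_p) \ne 1\}$ is negligible for only
finitely many $i$.
\end{prop}

We use the following form of the Bombieri--Vinogradov theorem \cite{MM};
see also \cite{MP}.

\begin{thm}[Murty and Murty]\label{thm:MM}
Let $F/\Q$ be a finite Galois extension with group $G$. Let $C$ be a conjugacy
class of $G$ which meets an abelian subgroup of index $h$, and let
$\theta<1/\max(2,h-2)$. Then, for every $A>0$,
\[
\sum_{\substack{d \le x^\theta \\ F \cap \Q(\zeta_d)=\Q}}
\left\lvert \#\{p \le x : \sigma_p \in C,\ d \mid p-1\}
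-\frac{\# C}{\# G} \cdot \frac{\li(x)}{\varphi(d)} \right\rvert
\; \ll_{F,\theta,A} \; \frac{x}{(\log x)^A}.
\]
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:independent}]
Let $I$ be a finite non-empty set of indices $i$ for which the set in question
is negligible. We bound $\# I$. Let $W$ be an even integer divisible by every
prime that ramifies in some $F_i$ with $i \in I$. Put $\beta(p)=1$ if
$p \nmid W$ and $p \not\equiv 1 \pmod{\ell}$ for every odd prime $\ell \mid W$.
Put $\beta(p)=0$ otherwise.

Let $x$ be large, $y=x^{1/600}$ and $z=y^{1/20}$. Let $P$ be the product of the
primes $\ell<z$ with $\ell \nmid W$. The fundamental lemma of sieve theory
\cite[Lemma 6.3]{IK} provides real weights $\lambda_d$, supported on divisors
$d<y$ of $P$, with $\lambda_1=1$ and $\lvert \lambda_d \rvert \le 1$, such that
\[
\nu(n) := \sum_{d \mid n} \lambda_d \; \ge \; 0 \quad \text{for all $n$},
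\qquad
\sum_d \frac{\lambda_d}{\varphi(d)} \; \ll \;
\prod_{\ell \mid P}\left(1-\frac{1}{\ell-1}\right).
\]
The implied constant here is absolute.

Let $i$, $j \in I$ and $F=F_iF_j(\zeta_W)$. The subgroup $\Gal(F/F_iF_j)$ is
central in $\Gal(F/\Q)$, and has index at most $576$. So every conjugacy class
meets an abelian subgroup of index at most $576$. Also
$F \cap \Q(\zeta_d)=\Q$ when $d \mid P$. We may therefore apply
Theorem~\ref{thm:MM} with $\theta=1/600$, whatever the value of $W$.
If $i \ne j$ then $\beta X_iX_j$, regarded as a class function on $\Gal(F/\Q)$,
has mean zero. Thus the main terms cancel, and
\[
\sum_{p \le x} \beta(p)\, \nu(p-1)\, X_i(\sigma_p)X_j(\sigma_p)
\; \ll_I \; \frac{x}{(\log x)^3}.
\]
In the same way,
\[
\sum_{p \le x} \beta(p)\, \nu(p-1) \; = \;
\li(x) \prod_{\substack{\ell \mid W \\ \ell>2}} \left(1-\frac{1}{\ell-1}\right)
\sum_d \frac{\lambda_d}{\varphi(d)} \; + \; O_I\left(\frac{x}{(\log x)^3}\right).
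\]
By Mertens' theorem the main term is at most $C_0\, x/(\log x)^2$, where $C_0$
is an absolute constant. Since $X_i^2 \le 1$, we conclude that
\begin{equation}\label{eqn:variance}
\sum_{p \le x} \beta(p)\, \nu(p-1) \Bigl(\sum_{i \in I} X_i(\sigma_p)\Bigr)^2
\; \le \; (C_0 \cdot \# I+o(1)) \, \frac{x}{(\log x)^2}.
\end{equation}

Every term on the left is non-negative. If $p \in \cH$ and
$\sqrt{x}<p \le x$, then all odd prime factors of $p-1$ exceed $x^{1/8}$, and
so $\beta(p)\nu(p-1)=1$. For all but $o(x/(\log x)^2)$ of these primes we have
$X_i(\sigma_p)=1$ for every $i \in I$. Hence the left-hand side of
\eqref{eqn:variance} is at least $(c \cdot (\# I)^2-o(1))\, x/(\log x)^2$, with
$c$ as in Theorem~\ref{thm:HB}. Letting $x \rightarrow \infty$ gives
$\# I \le C_0/c$.
\end{proof}

\section{Proof of Theorem~\ref{thm:full}}\label{sec:prooffull}

Let $E$ satisfy hypotheses (i) and (ii) of Theorem~\ref{thm:full}, and let
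$t_1$, $t_2 \ge 5$ be two primes as in (ii). We are free to replace $E$ by a
twist by a positive integer. As the reduction at $t_1$ and $t_2$ is potentially
multiplicative, we may suppose that it is multiplicative at $t_1$ and additive
at $t_2$. Then
\[
\ord_{t_1}(N)=1, \qquad \ord_{t_2}(N)=2.
\]
Twisting by a quadratic character $\chi$ of conductor coprime to $N$ multiplies
the root number by $\chi(-N)$. As $N$ is not a square, we may suppose also that
$E$ has root number $+1$.

Let $\Delta$ be the minimal discriminant. From $j(E)-1728=c_6^2/\Delta$ we see
that $\Delta$ has odd valuation at $t_1$ and $t_2$. Together with (i), this
shows that $\Gal(\Q(E[2])/\Q) \cong S_3$. As $j(E) \notin \Z$, the curve $E$
does not have complex multiplication.

Let $\Sigma$ consist of $\infty$ and the primes dividing $6N$. We say that a
prime $\ell \notin \Sigma$ has \textbf{type} $k$ if $\sigma_\ell$ acts on
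$E[2]$ with order $k$. Thus $\ell$ has type $2$ if and only if
$(\frac{\Delta}{\ell})=-1$. The elements of order $3$ in $S_3$ are commutators,
so by Chebotarev's theorem there is a prime $m_0$ of type $3$ which is a square
in $\Q_w$ for every $w \in \Sigma$.

We apply Lemma~\ref{lem:signs}, with $T$ the set of primes dividing $6Nm_0$.
Choosing the signs at $t_1$, $t_2$ and $m_0$ last, and in this order, we obtain
an admissible class $u \bmod v$ whose primes $p$ satisfy
\begin{equation}\label{eqn:class}
\left(\frac{-N}{p}\right)=1, \qquad
\left(\frac{\Delta}{p}\right)=-1, \qquad
\left(\frac{m_0}{p}\right)=-1.
\end{equation}
Every such $p$ has type $2$, and $E^{(-p)}$ has root number $+1$. For each
$w \in \Sigma$, all these primes have the same class in
$\Q_w^\times/\Q_w^{\times 2}$. Let $\cH$ be a Heath-Brown set for $u \bmod v$.

\subsection*{Selmer groups}
We control $2$-Selmer groups by the method of Mazur and Rubin
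\cite{MRtwists}. Identify $E^{(d)}[2]$ with $E[2]$, and for a place $w$ let
$\cK_w(d) \subseteq H^1(\Q_w,E[2])$ be the image of the Kummer map of
$E^{(d)}$. It depends only on the class of $d$ in
$\Q_w^\times/\Q_w^{\times 2}$. If $\ell \notin \Sigma$ and $\ell \nmid d$, then
$\cK_\ell(d)$ is the unramified subgroup $U_\ell$. If $\ell$ has type $3$ then
$H^1(\Q_\ell,E[2])=0$.

We recall the following from \cite[Section 4]{PR} and
\cite[Sections 3 and 5]{KMR}. Each group $H^1(\Q_w,E[2])$ carries a quadratic
form $Q_w$, independent of $d$, whose bilinear form is the local Tate pairing.
Every $\cK_w(d)$ is Lagrangian, which means that it is its own orthogonal
complement and $Q_w$ vanishes on it. Moreover $\sum_w Q_w(\loc_w \xi)=0$ for
every $\xi \in H^1(\Q,E[2])$.

Let $\ell$ have type $2$. Then $H^1(\Q_\ell,E[2])$ is a plane over $\F_2$, and
$Q_\ell$ takes different values at the two vectors outside the line $U_\ell$.
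So there is at most one Lagrangian other than $U_\ell$. If $\ord_\ell(d)$ is
odd then $\cK_\ell(d) \cap U_\ell=0$, by \cite[Lemma 2.11]{MRtwists}. Hence
there is exactly one other Lagrangian $V_\ell$, and $\cK_\ell(d)=V_\ell$
whenever $\ord_\ell(d)$ is odd.

Let $n$ be a product of distinct primes of type $2$. We define subgroups $S(n)$
and $S'(n)$ of $H^1(\Q,E[2])$ by local conditions. For both groups, the
condition is $V_\ell$ at the primes $\ell \mid n$, and $U_\ell$ at the other
primes $\ell \notin \Sigma$. At $w \in \Sigma$ the condition is $\cK_w(1)$ for
$S(n)$, and $\cK_w(-p)$ for $S'(n)$, where $p$ is any prime $\equiv u \pmod{v}$.

Let $\cM$ be the set of squarefree positive integers that are products of
primes of type $3$, and are squares in $\Q_w$ for all $w \in \Sigma$. Let
$m \in \cM$, and suppose that $n$ is also a square in $\Q_w$ for all
$w \in \Sigma$. Comparing local conditions, we find that
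\begin{equation}\label{eqn:Selmer}
\Sel_2(E^{(mn)})=S(n), \qquad \Sel_2(E^{(-mnp)})=S'(np),
\end{equation}
for every prime $p \equiv u \pmod{v}$ not dividing $n$.

\begin{lem}\label{lem:step}
Let $\ell \nmid n$ be a prime of type $2$. If $\loc_\ell S(n) \ne 0$ then
$\dim S(n\ell)=\dim S(n)-1$. Otherwise $\dim S(n\ell)=\dim S(n)+1$. The same
holds for $S'$.
\end{lem}
\begin{proof}
Let $\widetilde{S}$ be defined like $S(n)$, but with no condition at $\ell$. By
Poitou--Tate duality, $\loc_\ell \widetilde{S}$ is its own orthogonal
complement. As $\sum_w Q_w$ vanishes on global classes, $Q_\ell$ vanishes on
$\loc_\ell \widetilde{S}$. So this image is $U_\ell$ or $V_\ell$. In the first
case $S(n)=\widetilde{S}$, and $S(n\ell)$ is the kernel of $\loc_\ell$ on
$\widetilde{S}$. In the second case the roles of $S(n)$ and $S(n\ell)$ are
reversed. The proof for $S'$ is identical.
\end{proof}

A cocycle representing $\xi \in H^1(\Q,E[2])$ defines an action
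$P \mapsto \sigma P+\xi(\sigma)$ of $G_\Q$ on the four points of $E[2]$. Put
$X_\xi(\sigma)=0$ unless $\sigma$ acts linearly on $E[2]$ with order $2$. In
that case $E[2]/(\sigma-1)E[2]$ has order $2$, and we put $X_\xi(\sigma)=1$ or
$-1$ according as $\xi(\sigma)$ lies in $(\sigma-1)E[2]$ or not. Equivalently,
$X_\xi(\sigma)$ is $1$ if $\sigma$ permutes the four points by a transposition,
$-1$ if it does so by a $4$-cycle, and $0$ otherwise. So $X_\xi$ is a class
function depending only on $\xi$, it factors through an extension of degree at
most $24$, and
\begin{equation}\label{eqn:product}
X_\xi X_{\xi'} \; = \; X_{\xi+\xi'}.
\end{equation}
If $\ell$ has type $2$ and $\xi$ is unramified at $\ell$, then
$\loc_\ell \xi \ne 0$ if and only if $X_\xi(\sigma_\ell)=-1$.

\begin{lem}\label{lem:balanced}
If $\xi \ne 0$ then $X_\xi$ is balanced.
\end{lem}
\begin{proof}
Let $G$ be the image of $G_\Q$ in $E[2] \rtimes S_3 \cong S_4$. It surjects
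onto $S_3$, so $G \cap E[2]$ is $0$ or $E[2]$. In the first case $G$ has order
$6$. It then fixes one of the four points, which forces $\xi=0$. Therefore
$G=S_4$. This group has six transpositions and six $4$-cycles, so $X_\xi$ is
orthogonal to the trivial character and to the sign character. It is also
orthogonal to every character of $G_\Q$ that does not factor through $G$.
\end{proof}

\begin{lem}\label{lem:choice}
There is a product $n$ of distinct primes of type $2$, and a non-negligible
subset $\cH' \subseteq \cH$, such that
\[
\Sel_2(E^{(mn)})=0, \qquad \Sel_2(E^{(-mnp)})=0
\]
for all $m \in \cM$ and all $p \in \cH'$.
\end{lem}
\begin{proof}
An elliptic curve over $\Q$ with root number $+1$ and no rational point of
order $2$ has a $2$-Selmer group of even dimension. This follows from Monsky's
parity theorem \cite{Monsky} and the Cassels--Tate pairing. By
\eqref{eqn:Selmer}, the groups $S(1)$ and $S'(p)$ have even dimension, for any
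prime $p \equiv u \pmod{v}$. So $S'(1)$ has odd dimension, by
Lemma~\ref{lem:step}.

Let $\xi$, $\xi'$ be non-zero classes, possibly equal. Let $Y \subset G_\Q$ be
the fibre over $u \in (\Z/v\Z)^\times=\Gal(\Q(\zeta_v)/\Q)$. On $Y$ the
functions $X_\xi$ and $X_{\xi'}$ take the values $\pm 1$. By
\eqref{eqn:product} and Lemma~\ref{lem:balanced}, the function
$(1-X_\xi)(1-X_{\xi'})$ has mean $1$ or $2$ on $Y$. By Chebotarev's theorem
there are thus infinitely many primes $\ell \equiv u \pmod{v}$ with
$\loc_\ell \xi \ne 0$ and $\loc_\ell \xi' \ne 0$.

We may therefore choose distinct primes $\ell_1,\ell_2,\dotsc$, all
$\equiv u \pmod{v}$, with the following property. Put
$n_i=\ell_1 \cdots \ell_i$ and $n_0=1$. Then $\loc_{\ell_{i+1}}$ is non-zero
on $S(n_i)$ if $S(n_i) \ne 0$, and non-zero on $S'(n_i)$ if $S'(n_i) \ne 0$. By
Lemma~\ref{lem:step}, each step replaces the dimension $e$ of either group by
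$\lvert e-1 \rvert$. Hence, for all large even $i$,
\[
S(n_i)=0, \qquad S'(n_{i-1})=0, \qquad S'(n_i)=\{0,\xi_i\}
\]
with $\xi_i \ne 0$. The class $\xi_i$ is ramified at $\ell_i$, as otherwise it
would lie in $S'(n_{i-1})$. It is unramified at $\ell_j$ for $j>i$. So the
$\xi_i$ are distinct.

By \eqref{eqn:product} and Lemma~\ref{lem:balanced}, the functions $X_{\xi_i}$
satisfy the hypotheses of Proposition~\ref{prop:independent}. So there is a
large even $i$ for which
\[
\cH' \; = \; \{p \in \cH \; : \; p \nmid n_i,\ X_{\xi_i}(\sigma_p)=-1\}
\]
is not negligible. Let $n=n_i$. As $i$ is even, $n$ is a square in $\Q_w$ for
all $w \in \Sigma$. We have $S(n)=0$, and Lemma~\ref{lem:step} gives
$S'(np)=0$ for $p \in \cH'$. Now apply \eqref{eqn:Selmer}.
\end{proof}

To return to $L$-values we use the following special case of the $2$-converse
theorem \cite{Converse}.

\begin{thm}[OpenAI]\label{thm:converse}
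Let $A/\Q$ be an elliptic curve with $\Sel_2(A)=0$. Then $L(A,1) \ne 0$.
\end{thm}

\subsection*{Proof of Theorem~\ref{thm:full}}
Let $n$ and $\cH'$ be as in Lemma~\ref{lem:choice}. For $m \in \cM$, let $m'$
be the squarefree part of $mm_0$. Then $m \mapsto m'$ is an involution of
$\cM$. By \eqref{eqn:class} and Lemma~\ref{lem:obstructed}(a), there is some
$d \in \{mn,\, m'n\}$ such that the primes of $\cH'$ that are not obstructed
for $E^{(d)}$ form a non-negligible set.

By Lemma~\ref{lem:choice} and Theorem~\ref{thm:converse}, we have
$L(E^{(d)},1) \ne 0$, and $L(E^{(-dp)},1) \ne 0$ for all $p \in \cH'$. Apply
Propositions~\ref{prop:even} and~\ref{prop:odd} to $E^{(d)}$. We discard the
primes excluded there and those with $a_p(E^{(d)})=0$, which together form a
negligible set. This leaves infinitely many primes $p$ such that
$L(E^{(d)},\chi,1) \ne 0$ for every character $\chi$ of $p$-power conductor. By
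Lemma~\ref{lem:points},
\[
E^{(d)}(\Q(\mu_{p^\infty})) \; = \; E^{(d)}(\Q)
\]
for infinitely many $p$, and this group is finite. By (i) it has odd order, so
a non-zero element gives a torsion point of $E$ with field of definition
$\Q(\sqrt{d})$. By Ribet's theorem this happens for only finitely many $d$.

It remains to count the values of $d$. The primes of type $3$ form a Frobenian
set of density $1/3$. By Delange's Tauberian theorem, as in \cite{Serre}, there
are $\gg X/(\log X)^{2/3}$ squarefree products of such primes up to $X$. These
products form a group modulo squares, in which $\cM$ has finite index. So the
same lower bound holds for $\cM$. Each pair $\{m,m'\}$ supplies a value
$d \le m_0nm$, and different pairs supply different values. This gives the
stated count. \qed

\end{document}
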